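\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center}
{\bf \Large Mapping Class Groups of Nonorientable Surfaces\\[0.09in] and Coverings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $R$ be a closed nonorientable surface of genus at least $80$, let $K$ be a finite index subgroup of its mapping class group, and let $\Sigma$ be any surface of finite type, orientable or not. We prove that every injective homomorphism from $K$ to the mapping class group of $\Sigma$ is obtained by lifting to an unbranched covering $\Sigma\to R$. No bound is placed on $\Sigma$ or on the index of $K$. This determines all the mapping class groups in which that of $R$ virtually embeds. The covering is assembled from coverings of orientable subsurfaces of bounded genus, and the finite index hypothesis is needed only on these subsurfaces.
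\end{abstract}

\section{Introduction}

Let $R$ be a closed connected surface, orientable or not. Let $\Sigma$ be a connected surface of finite type, that is, a closed surface with finitely many (possibly no) points removed. We write $Mod_R^*$ and $Mod_\Sigma^*$ for the groups of isotopy classes of all their homeomorphisms. For a subsurface $Y$, the subgroup of classes supported in $Y$ is denoted by $Mod(Y)$. If $\chi(R)<0$ and $p:\Sigma\to R$ is a finite unbranched covering, then lifting embeds a finite index subgroup of $Mod_R^*$ in $Mod_\Sigma^*$. A homomorphism $\varphi$ from a subgroup $K$ of $Mod_R^*$ to $Mod_\Sigma^*$ is \emph{induced by $p$} if $p\circ\varphi(g)$ is homotopic to $g\circ p$ for every $g\in K$. We prove three theorems.

\begin{theorem}\label{A}
Suppose that $R$ is nonorientable of genus at least $80$, and that $K$ has finite index in $Mod_R^*$. If $\varphi:K\to Mod_\Sigma^*$ is an injective homomorphism, then $\Sigma$ is closed and $\varphi$ is induced by a covering $\Sigma\to R$.
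\end{theorem}

\begin{theorem}\label{B}
Suppose that $R$ is nonorientable of genus $g\ge80$. Some finite index subgroup of $Mod_R^*$ embeds in $Mod_\Sigma^*$ if and only if $\Sigma$ is closed and, for some integer $d\geq1$, it is nonorientable of genus $d(g-2)+2$ or orientable of genus $d(g-2)+1$. Up to conjugation, a given finite index subgroup has only finitely many embeddings in $Mod_\Sigma^*$.
\end{theorem}

\begin{theorem}\label{C}
Suppose that $\chi(R)\le-78$. Let $K$ be a subgroup of $Mod_R^*$ such that $K\cap Mod(Y)$ has finite index in $Mod(Y)$ for every orientable subsurface $Y$ of genus $28$ with one boundary component. If $\varphi:K\to Mod_\Sigma^*$ is an injective homomorphism, then $\Sigma$ is closed and $\varphi$ is induced by a covering $\Sigma\to R$.
\end{theorem}

Theorem \ref{A} is a case of Theorem \ref{C}. In section 2 we take a homomorphism defined on a finite index subgroup of the mapping class group of a once punctured orientable surface. It sends nonseparating curves to multicurves, and we show that this map descends to homology. In section 3 we use the map on homology to produce coverings of the orientable subsurfaces of $R$. In section 4 we glue these coverings and prove the theorems. The gluing is needed because the complex analytic arguments of sections 2 and 3 do not apply to a nonorientable surface.

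For $\Sigma=R$ orientable, the injective homomorphisms of finite index subgroups were classified by Irmak \cite{Ir1,Ir2,Ir3}, who extended a theorem of Ivanov \cite{Iv1} by means of superinjective maps; see also \cite{BM,Sha}. The closest earlier result to ours is the theorem of Irmak and Paris \cite{IP}, which treats $\Sigma=R$ nonorientable of genus at least $5$. Embeddings that come from coverings were constructed and studied in \cite{BC,GGM,KK,ALS}. Mirzakhani conjectured that every homomorphism between mapping class groups with infinite image comes from a manipulation of surfaces (see \cite{AS}). For full pure mapping class groups of orientable surfaces, Aramayona and Souto \cite{AS} and de Pool \cite{dP} proved this under bounds on the genus of the target; see \cite{dPS} for holomorphic maps. Theorem \ref{A} proves the conjecture for embeddings of finite index subgroups when the source is closed and nonorientable of large genus, and the target is arbitrary.

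Our main analytic input is a theorem of Daskalopoulos and Mese, quoted in Lemma \ref{holo}. Claim 1 in the proof of Theorem \ref{lift} adapts an argument of Kra \cite{Kra} and McMullen \cite{Mc2}. Recovering a covering from integrals of quadratic differentials is in the spirit of Royden \cite{Ro} and of Benirschke and Serv\'an \cite{BS}. We also use Putman's way of deducing connectivity from a generating set \cite{Pu}, and arc surgery as in Hatcher \cite{Ha}. The bounds on the genus come from the method. We do not treat punctured $R$ or homomorphisms that are not injective.

\section{Properties of the Induced Map on Nonseparating Curves}

For an oriented surface $W$, let $Mod_W[3]$ be the group of orientation preserving classes that act trivially on $H_1(W;\Z_3)$. We use the following facts from \cite{Iv2}. This group is torsion free. If one of its elements preserves a multicurve, then it preserves each curve, each side of each curve and each complementary component, and on each component it is trivial or of infinite order. A subgroup has a canonical reduction system, and acts on each complementary component trivially or irreducibly. An irreducible subgroup is virtually cyclic or contains two independent pseudo-Anosov classes. In the second case its centralizer is finite.

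In this section $Y$ is an oriented surface of genus $k\ge9$ with one puncture $x$, and $W$ is an oriented surface of finite type. Filling in the punctures gives closed surfaces $\bar Y$ and $\bar W$. Let $G$ be a finite index subgroup of $Mod_Y[3]$, and put $G_M=G\cap Mod(M)$ for a subsurface $M$. We fix a homomorphism $\rho:G\to Mod_W[3]$ that is \emph{large}: its image contains two independent pseudo-Anosov classes, and it is injective on some subgroup $A\cong\Z^3$.

\begin{lemma}\label{holo}
After reversing the orientation of $W$ if necessary, there is a $\rho$-equivariant holomorphic map of Teichm\"uller spaces $F:\T(Y)\to\T(W)$.
\end{lemma}

\begin{proof}
Daskalopoulos and Mese prove the following (\cite{DM1}; in this form, \cite[Theorem 26]{DM2}). Let $B$ be a smooth quasi-projective variety, and let $\pi_1(B)\to Mod_W$ be a homomorphism whose image contains two independent pseudo-Anosov classes. Then there is an equivariant pluriharmonic map from the universal cover of $B$ to $\T(W)$. It is holomorphic or conjugate holomorphic if its real rank is at least $3$ at some point.

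We apply this to $B=\T(Y)/G$. The induced map $\T(Y)/A\to\T(W)/\rho(A)$ is a homotopy equivalence of manifolds homotopy equivalent to a $3$-torus. It pulls back some $3$-form nontrivially, so its rank is at least $3$ somewhere.
\end{proof}

So $B$ carries a holomorphic, hence algebraic, family of curves with fibre $W$. We recall how such a family degenerates. Let $\sigma$ be a multicurve on $Y$ and let $n$ be sufficiently divisible. Near the boundary stratum where $\sigma$ is pinched, use $n$-th roots $s_c$ of the plumbing parameters, $c\in\sigma$, as coordinates. In these coordinates the family extends to a family of stable curves \cite{dJO}. Its vanishing cycles form a multicurve $\lambda(\sigma)$ on $W$, possibly empty. The node of $\gamma\in\lambda(\sigma)$ has local equation $uv=\prod_c s_c^{\,nw_\gamma(c)}$ with $w_\gamma(c)\ge0$. For the Dehn twist $t_c$ we get
\[
\rho(t_c^n)=\prod_\gamma t_\gamma^{\,nw_\gamma(c)} .
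\]
Thus $\lambda(c)=\{\gamma: w_\gamma(c)>0\}$ depends only on $c$, and $\lambda(\sigma)=\bigcup_{c\in\sigma}\lambda(c)$. The map $\lambda$ is equivariant and preserves disjointness.

Let $Z$ be a complete curve in the open stratum of $\sigma$. After passing to a finite cover of $Z$, each component $V$ of $W\setminus\lambda(\sigma)$ gives a holomorphic family of pointed curves over $Z$. Let $\psi'$ and $\psi''$ denote the degrees on $Z$ of the cotangent lines to the two branches of a node. The local equation gives
\begin{equation}\label{psi}
\psi'_\gamma+\psi''_\gamma=\sum_{c\in\sigma}w_\gamma(c)\,(\psi'_c+\psi''_c).
\end{equation}
Suppose that a cotangent line of $V$ has nonzero degree. Then the family given by $V$ is not isotrivial, so its monodromy group is irreducible \cite{Shi,Mc1}. This group has a nonzero rational cohomology class of degree two, so it is not virtually cyclic. Hence it contains two independent pseudo-Anosov classes.

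The components of $Y\setminus\sigma$ are called the \emph{pieces} of $\sigma$. We call $\sigma$ \emph{admissible} if every piece has genus at least two, and every curve of $\sigma$ is nonseparating and borders two different pieces. A piece $M$ \emph{moves} a component $V$ of $W\setminus\lambda(\sigma)$ if $G_M$ acts nontrivially on $V$. A \emph{strip} is a subsurface bounded by two homologous nonseparating curves.

\begin{lemma}\label{label}
Let $\sigma$ be admissible with $\lambda(\sigma)\ne\emptyset$.

(i) Each component $V$ of $W\setminus\lambda(\sigma)$ is moved by exactly one piece $M$, called its \emph{label}, and $G_M$ induces two independent pseudo-Anosov classes on $V$.

(ii) If $c\in\sigma$ and $\gamma\in\lambda(c)$, then the two sides of $\gamma$ are labelled by the two pieces that $c$ borders.

(iii) If $c,c'\in\sigma$ are distinct, then $\lambda(c)$ and $\lambda(c')$ have no curve in common. The same holds for any two disjoint curves whose union is nonseparating.
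\end{lemma}

\begin{proof}
For each piece $M$ there is a complete curve $Z_M$ in the stratum along which only $M$ varies, and on which the cotangent lines at all marked points of $M$ have positive degree. To find one, fix a closed Riemann surface of the genus of $M$ with a nonconstant map $e$ to an elliptic curve. Let the marked points $y_i$ vary subject to $e(y_i)=e(y_1)+a_i$, where $a_1=0,a_2,\dots$ are distinct.

Let $\gamma\in\lambda(c)$, and let $c$ border $M$ and $M'$. By (\ref{psi}) on $Z_M$, the group $G_M$ induces two independent pseudo-Anosov classes on a component $V$ adjacent to $\gamma$. The groups of the other pieces commute with $G_M$, so they act trivially on $V$. The same argument applies to $M'$, which therefore labels the other side of $\gamma$. Every component is adjacent to some $\gamma$. This proves (i) and (ii).

By (ii), two curves of an admissible multicurve whose images share a curve must border the same pair of pieces. If $c\cup c'$ is nonseparating, cut off a strip of genus two next to each of $c$ and $c'$. This gives an admissible multicurve in which they border different pairs. If $c,c'\in\sigma$ and $c\cup c'$ separates, then it bounds two strips of genus at least two. One of these has genus at least four, and cutting it into two strips of genus at least two has the same effect. This proves (iii).
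\end{proof}

Labels are compatible with refinement. If $\sigma\subset\sigma'$ are admissible and $\lambda(\sigma)\neq\emptyset$, then a component labelled by a piece $M'$ of $\sigma'$ lies in a component labelled by the piece of $\sigma$ that contains $M'$.

\begin{lemma}\label{side}
Let $a$ be an oriented nonseparating curve and let $\gamma\in\lambda(a)$. The side of $\gamma$ labelled by the piece on the left of $a$ is the same for all admissible $\sigma$ containing $a$.
\end{lemma}

\begin{proof}
Let $M$ be the piece of $\sigma$ on the left of $a$. It contains an unpunctured strip $L$ of genus two that lies on the left of $a$ and has $a$ in its boundary. The multicurve $\partial L$ is admissible. Let $V_L$ be the component of $W\setminus\lambda(\partial L)$ adjacent to $\gamma$ and labelled by $L$. The group $G_L$ acts irreducibly on $V_L$ and fixes $\lambda(\sigma)$, so $V_L$ lies in a component of $W\setminus\lambda(\sigma)$. That component is moved by $M$. So $\sigma$ and $\partial L$ give the same side.

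It remains to compare the different strips $L$. Any two that lie in a strip of genus three on the left of $a$ give the same side, by the first paragraph. Fix such a pair $L\subset L^+$, with $L^+$ unpunctured of genus three. The group $Mod(Y\setminus a)$ acts transitively on the strips $L$. It has a standard generating set of Dehn twists $s$, each supported in $L^+$ or outside $L$. For every $g$ in this group, $gL$ and $gsL$ lie in $gL^+$. The lemma follows by induction on word length.
\end{proof}

Orient each $\gamma\in\lambda(a)$ so that this side is on its left, and define
\[
\Phi(a)=\sum_{\gamma\in\lambda(a)}[\gamma]\in H_1(\bar W;\Z).
\]
The map $\Phi$ is $\rho$-equivariant, and it changes sign with the orientation of $a$.

\begin{lemma}\label{linear}
The map $\Phi$ is induced by a linear map $H_1(\bar Y;\Z)\to H_1(\bar W;\Z)$, which we also call $\Phi$.
\end{lemma}

\begin{proof}
Let $M$ be a piece of an admissible multicurve. By Lemma \ref{label}, the union of the components labelled by $M$ is bounded by $\lambda(\partial M)$. Hence
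\begin{equation}\label{bdry}
\sum_{c\subset\partial M}\Phi(c)=0,
\end{equation}
where $M$ lies on the left of each $c$.

Let $a,a'$ be disjoint and homologous. If both strips that they bound have genus at least two, then $\Phi(a)=\Phi(a')$ by (\ref{bdry}). Otherwise we cut the larger strip into two strips of genus at least two, and apply (\ref{bdry}) twice. Any two homologous nonseparating curves are joined by a sequence of homologous curves in which consecutive ones are disjoint. On $\bar Y$ this is \cite[Theorem 1.9]{Pu}, and moving a curve across $x$ is one more step of the same kind. So $\Phi$ is a function on primitive homology classes.

Suppose that $u,v$ span a direct summand of rank two and $\langle u,v\rangle=0$. Then $u$, $v$ and $-u-v$ are represented by an admissible multicurve with two pieces. So $\Phi(u+v)=\Phi(u)+\Phi(v)$.

For $\langle u,v\rangle=\pm1$ put $\epsilon(u,v)=\Phi(u+v)-\Phi(u)-\Phi(v)$. Let $(u',v')$ be a second such pair, orthogonal to the first. As $\epsilon$ is symmetric, we may assume $\langle u',v'\rangle=-\langle u,v\rangle$. Expanding $\Phi$ on both sides of
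\[
(u+u')+(v+v')=(u+v)+(u'+v')
\]
by the previous paragraph gives $\epsilon(u,v)+\epsilon(u',v')=0$. Using three mutually orthogonal pairs we get $\epsilon=0$.

Let $\ell$ be the linear map that agrees with $\Phi$ on one symplectic basis. If $\ell$ and $\Phi$ agree on a symplectic basis $\{e_i,f_i\}$, then they agree on its image under a transvection along $e_i$, $f_i$ or $e_i-e_{i+1}$, and under the inverse of such a transvection. These transvections generate the symplectic group. So $\ell=\Phi$ on all primitive classes.
\end{proof}

\begin{lemma}\label{nonzero}
If $\rho$ is injective, then $\Phi\ne0$.
\end{lemma}

\begin{proof}
Since $\rho$ is injective, $\lambda(c)\neq\emptyset$ for every curve $c$. Assume that $\Phi=0$. Fix an oriented nonseparating curve $a$ and a curve $\gamma\in\lambda(a)$. Call an admissible $\sigma$ \emph{transverse} if $a$ crosses at least two of its curves, crosses each at most once, and meets each piece in at most one arc. Then $a$ traces an oriented embedded cycle in the dual graph of $\sigma$.

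Use geodesic representatives on $W$, and push $\gamma$ slightly to its left. The labels met by the resulting curve form a closed path in the dual graph of $\sigma$. This path lies in the cycle. Indeed, $\gamma$ crosses $\lambda(c)$ only if $a$ crosses $c$, so it is enough to exclude a constant path at a piece $M$ disjoint from $a$. In that case $G_M$ fixes $\gamma$, so by Lemma \ref{label}(i) we have $\gamma\in\lambda(c)$ for some $c\subset\partial M$. But $a\cup c$ is nonseparating, because $a$ crosses a curve of $\sigma$ once and $c$ misses that curve. This contradicts Lemma \ref{label}(iii).

The degree of the path is $\pm\langle[\gamma],\Phi(b)\rangle=0$, where $b\in\sigma$ is crossed by $a$. So the path lifts to a closed path in the universal cover of the cycle, which is an oriented line. Let $\mathrm{top}(\sigma)$ be the piece at which the lifted path reaches its maximum. If $\sigma\subset\sigma'$ are transverse, then $\mathrm{top}(\sigma')\subset\mathrm{top}(\sigma)$.

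Let $H$ be the group of orientation preserving classes that fix the oriented curve $a$. For $h\in H\cap G$ we have $\mathrm{top}(h\sigma)=h\,\mathrm{top}(\sigma)$. For a piece $M$ of $\sigma$, let $m(M)$ be the proportion of cosets $(H\cap G)h$ in $H$ with $\mathrm{top}(h\sigma)=hM$. These numbers are $H$-invariant and additive under refinement. They sum to $1$ over the pieces of $\sigma$, and they vanish on pieces that miss $a$.

\medskip
\noindent Claim: If $P$ is a strip of genus two or three with $\partial P$ transverse, then $m(P)=0$.

\medskip
\noindent Proof: Since $k\geq9$, we can extend $\partial P=\{b_2,b_3\}$ to a transverse multicurve $\{b_1,b_2,b_3,c\}$ with three pieces $A$, $P$, $B$. Here $a$ misses $c$, $\partial A=\{b_1,b_2,c\}$, $\partial B=\{b_3,b_1,c\}$, and $A$ is unpunctured of genus two. Keep $A$, and choose a strip $P'$ outside $A$ that misses $a$, has $c$ in its boundary, and is homeomorphic to $P$. Then $m(A\cup P)=m(A)+m(P)$, while $m(A\cup P')=m(A)$. By the classification of surfaces, an element of $H$ takes $A\cup P$ to $A\cup P'$. So $m(P)=0$.

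\medskip
As $k-1$ is a sum of twos and threes, there is a transverse multicurve all of whose pieces are such strips. This contradicts $\sum m(P)=1$.
\end{proof}

\section{Coverings of Orientable Subsurfaces}

We keep the notation of section 2 for the next theorem. We call $\rho$ a \emph{lifting} if there is a branched covering $p:\bar W\to\bar Y$, of either orientation, with the following properties. It is unbranched away from $x$, it sends the punctures of $W$ to $x$, and $\rho(g)$ is a lift of $g$ for all $g$ in a finite index subgroup of $G$.

\begin{theorem}\label{lift}
If $\rho$ is large and $\Phi\neq0$, then $\rho$ is a lifting.
\end{theorem}

\begin{proof}
For $b\in\T(Y)$, write $C$ for the closed Riemann surface of $b$ and $X$ for that of $F(b)$. Let $Q\subset X$ be the set of marked points. The cotangent space at $F(b)$ is the space $\mathcal Q$ of quadratic differentials on $X$ that are holomorphic off $Q$ and have at most simple poles. For $q\in\mathcal Q$, the differential $dF^*q$ on $C$ has at most a simple pole at $x$ and no other pole.

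By Poincar\'e duality, $\Phi$ gives a nonzero equivariant map $\tau:H^1(\bar Y)\to H^1(\bar W)$. The group $G$ acts irreducibly on $H^1(\bar Y;\mathbb C)$, so $\tau$ is injective. By the theorem of the fixed part \cite[4.1]{De}, the Hodge components of $\tau$ are also equivariant. Those of types $(1,-1)$ and $(-1,1)$ have nonzero kernel, so they vanish. Thus $\tau$ takes holomorphic forms to holomorphic forms. It multiplies the intersection form by a constant $d$, and $d>0$ by the Riemann bilinear relations.

\medskip
\noindent Claim 1: Let $\tau$ be any real linear map that multiplies the intersection form by some $d>0$, and takes holomorphic forms to holomorphic forms at every point of an open set $U\subset\T(Y)$. Then on $U$ we have, for all $q\in\mathcal Q$ and all nonzero holomorphic $1$-forms $\omega$ on $C$,
\begin{equation}\label{int}
\int_X q\,\frac{\overline{\tau\omega}}{\tau\omega}=\int_C (dF^*q)\,\frac{\bar\omega}{\omega}.
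\end{equation}

\noindent Proof: By Rauch's formula, the derivative of the period map pairs two holomorphic forms with a Beltrami differential by integrating their product against it. As $\tau$ is constant, this gives $dF^*((\tau\omega)^2)=d\,\omega^2$. Let $v$ be the tangent vector given by $\bar\omega/\omega$. It has Teichm\"uller norm at most $1$. The Teichm\"uller metric is the Kobayashi metric \cite{Ro}, so $dF(v)$ is represented by some $\mu$ with $\|\mu\|_\infty\le1$. We have
\[
\int_X(\tau\omega)^2\mu=d\int_C|\omega|^2=\int_X|\tau\omega|^2 .
\]
This forces $\mu=\overline{\tau\omega}/\tau\omega$ almost everywhere, which is (\ref{int}).

\medskip
\noindent Claim 2: In the situation of Claim 1, put $q'=dF^*q$. For generic $\omega$ and all holomorphic $1$-forms $\zeta,\zeta'$ on $C$,
\begin{equation}\label{sum}
\sum_{z} \frac{q(z)\,\overline{\tau\zeta(z)\,\tau\zeta'(z)}}{|(\tau\omega)'(z)|^2}
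=\sum_{y} \frac{q'(y)\,\overline{\zeta(y)\,\zeta'(y)}}{|\omega'(y)|^2}.
\end{equation}
Here $y$ runs over the zeros of $\omega$, and $z$ over the zeros of $\tau\omega$ that are not base points of the system $\tau H^0(C,K_C)$. Each term is independent of the local coordinate.

\medskip
\noindent Proof: Generic means that these zeros are simple and are not poles of $q$ or $q'$, and that $\tau\omega$ has the least possible order at each base point. Choose $\zeta$ such that $\zeta$ and $\tau\zeta$ do not vanish at these zeros. Put $u=\omega/\zeta$, and let $\eta$ be the push-forward under $u$ of the finite complex measure $q'\bar\zeta/\zeta$. For $t\in\mathbb C$,
\[
\int_C q'\,\frac{\overline{\omega-t\zeta}}{\omega-t\zeta}=\int\frac{\overline{u-t}}{u-t}\,d\eta(u).
\]
Applying $\partial^2/\partial\bar t^{\,2}$ in the sense of distributions gives $\pi\eta$. The same computation applies on $X$, so by (\ref{int}) the two push-forward measures are equal. Both have continuous densities near $0$. Their values at $0$ are the two sides of (\ref{sum}) with $\zeta'=\zeta$. The claim follows by continuity in $\zeta$ and polarization.

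\medskip
\noindent Claim 3: There is a nonempty open ball $U\subset\T(Y)$ over which there is a holomorphic family of nonconstant maps $f:X\to C$.

\medskip
\noindent Proof: Let $C$ be neither hyperelliptic nor trigonal. Suppose that $\sum_i\zeta_i\zeta_i'=0$ on $C$, and put $q=\sum_i\tau\zeta_i\,\tau\zeta_i'$. Summing (\ref{sum}) over $i$ gives
\[
\sum_z|q(z)|^2/|(\tau\omega)'(z)|^2=0 .
\]
The points $z$ move with $\omega$, so $q=0$. Hence the nonconstant map $X\to\mathbb P^{k-1}$ given by $\tau H^0(C,K_C)$ has its image in every quadric containing the canonical curve. By Petri's theorem its image is the canonical curve $C$. The linear system depends holomorphically on $b$, and so does its base divisor on a suitable ball.

\medskip
\noindent Claim 4: For $b\in U$, the map $f$ sends $Q$ and all its ramification points to $x$.

\medskip
\noindent Proof: Claim 1 applies on $U$ with $\tau=f^*$. It shows that, for $q\in\mathcal Q$, the meromorphic differential $\nu=f_*q-dF^*q$ satisfies $\int_C\nu\,\bar\omega/\omega=0$ for all $\omega$. The computation in Claim 2 now gives
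\[
\sum_y\nu(y)\,\overline{\zeta(y)}^{\,2}/|\omega'(y)|^2=0
\]
whenever the zeros $y$ of $\omega$ are simple and are not poles of $\nu$.

Suppose that $\nu$ has a pole $y_0$. As $C$ is not hyperelliptic, some $\omega_0$ has simple zeros, one of which is $y_0$, and no other of which is a pole of $\nu$. Take $\zeta(y_0)\ne0$ and $\omega=\omega_0-t\zeta$, and let $t\to0$. Exactly one term of the sum is unbounded, which is impossible. So $f_*q$ has no pole other than $x$, for every $q\in\mathcal Q$.

Let $z$ be a ramification point or a point of $Q$, and put $y=f(z)$. Choose $\omega$ with $\omega(y)\neq0$, and a point $z'\in X$ over a zero of $\omega$. Let $\xi$ be a $1$-form on $X$ whose only poles are simple poles at $z$ and $z'$. Then $q=f^*\omega\cdot\xi$ lies in $\mathcal Q$, and $f_*q=\omega\cdot f_*\xi$ has a pole at $y$. So $y=x$.

\medskip
By Claim 4 the maps $f$ form a family of unbranched coverings of $C\setminus\{x\}$, so they all have the topological type of one branched covering $p:\bar W\to\bar Y$. On $U$, the map $F$ agrees with the holomorphic map $p^*:\T(Y)\to\T(W)$ that pulls back complex structures. Hence $F=p^*$ everywhere. Every $g$ in some finite index subgroup of $G$ has a lift $\tilde g\in Mod_W[3]$. Then $\rho(g)^{-1}\tilde g$ fixes a point of $\T(W)$ and lies in a torsion free group. So $\rho(g)=\tilde g$.
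\end{proof}

From now on $R$, $K$ and $\varphi$ are as in Theorem \ref{C}. Until the proof of that theorem we assume that $\Sigma$ is orientable.

A \emph{block} is an orientable subsurface of $R$ with one boundary component and genus between $9$ and $28$. Since $\chi(R)\le-78$, every block lies in a block of genus $28$. So $K\cap Mod(Y)$ has finite index in $Mod(Y)$ for every block $Y$. The group $Mod(Y)$ is a central extension, by the boundary twist, of the orientation preserving mapping class group of the interior of $Y$ \cite{St1}. We regard this interior as a once punctured surface.

Let $K_Y$ be a finite index subgroup of $K\cap Mod(Y)$ with $\varphi(K_Y)\subset Mod_\Sigma[3]$. We shrink it whenever needed. Cut $\Sigma$ along the canonical reduction system of $\varphi(K_Y)$. If the action on a component $W$ contains two independent pseudo-Anosov classes, then the centre acts trivially on $W$. The action is then a homomorphism $\rho$ from a group $G$ as in section 2. We call $W$ a \emph{covering component} of $Y$ if this $\rho$ is a lifting.

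\begin{lemma}\label{exist}
Every block $Y$ has a covering component.
\end{lemma}

\begin{proof}
Let $N_W\subset K_Y$ be the kernel of the action on $W$. The intersection of the groups $N_W$ is abelian, since $\varphi$ embeds it in a group of multitwists. In $G$, two nontrivial normal subgroups never commute. If every $N_W$ had nontrivial image in $G$, then an iterated commutator of the $N_W$ would lie in their intersection and have nonabelian image in $G$. So some $N_W$ is central. For this $W$ the homomorphism $\rho$ is injective and large. We conclude by Lemma \ref{nonzero} and Theorem \ref{lift}.
\end{proof}

\begin{lemma}\label{nest}
Let $M\subset Y$ be blocks of different genus. The covering components of $M$ are exactly the components of the preimages $p^{-1}(M)\subset W$, where $W$ runs over the covering components of $Y$ and $p$ is a covering that induces the action on $W$.
\end{lemma}

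\begin{proof}
Let $W$ be a covering component of $Y$. The complement of $M$ in $Y$ has positive genus, and so does each component of its preimage. Hence the boundary curves of $p^{-1}(M)$ are essential and pairwise nonisotopic. The group $K_M$ acts by lifts on each component of $p^{-1}(M)$, and trivially on the rest of $W$. Pseudo-Anosov classes lift to pseudo-Anosov classes. So each of these components is a covering component of $M$.

Conversely, let $V$ be a covering component of $M$, with covering $p_V$. The group $K_M$ fixes the reduction system of $K_Y$, so $V$ lies in one of its complementary components $W$. The action $\rho$ of $K_Y$ on $W$ is irreducible. It is injective on the group generated by powers of the twists about three disjoint curves of $M$ with nonseparating union, as one sees on $V$. So $\rho$ is large.

Let $a,b\subset M$ be oriented curves that meet once. The curves of $\lambda(a)$ and $\lambda(b)$ inside $V$ are the components of $p_V^{-1}(a)$ and $p_V^{-1}(b)$, and the others are disjoint from these. Choose the strip $L$ of Lemma \ref{side} inside $M$. The group $G_L$ acts nontrivially on each component of $p_V^{-1}(L)$. So the orientations given by that lemma are the lifted ones, up to one common sign. For a component $\gamma$ of $p_V^{-1}(a)$ we get
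\[
\langle[\gamma],\Phi(b)\rangle=\pm\deg(\gamma\to a)\ne0 .
\]
By Theorem \ref{lift}, $W$ is a covering component of $Y$. By the first paragraph, $V$ is a component of $p^{-1}(M)$.
\end{proof}

In particular, if $M$ is a block of genus at most $27$, then each of its covering components is a compact subsurface $V$ of $\Sigma$ with an \emph{unbranched} covering $p:V\to M$ that induces the action of $K_M$.

\begin{lemma}\label{uniq}
This covering $p$ is unique up to homotopy.
\end{lemma}

\begin{proof}
Let $p,p'$ be two such coverings. Let $E$ be the group of automorphisms of $\pi_1(V)$ that represent elements of $\varphi(K_M)$. Through $p_*$, each element of $E$ extends uniquely to $\pi_1(M)$. This embeds $E$ with finite index in the mapping class group of the interior of $M$ with one additional marked point. The covering $p'$ gives a second such embedding, and the two agree after forgetting the marked point.

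By \cite{Iv1,Ir2}, the two embeddings differ by conjugation by an extended mapping class $h$. Both send $\pi_1(V)$ to a finite index subgroup of the point-pushing group $\pi_1(M)$, so $h$ fixes the marked point. After the marked point is forgotten, $h$ centralizes a finite index subgroup and so is trivial. Thus $h\in\pi_1(M)$, and $p_*$ and $p'_*$ are conjugate.
\end{proof}

Let $\pi=\pi_1(R)$ and $\pi'=\pi_1(\Sigma)$ act on the universal covers $\tilde R$ and $\tilde\Sigma$. A \emph{lift} of a connected subsurface is a component of its preimage. Let $M$ be a block of genus at most $27$, and let $\tilde M$ be a lift, with stabilizer $\pi_{\tilde M}$. For each lift $\tilde V$ of a covering component of $M$, the covering $p$ determines homeomorphisms $\tilde M\to\tilde V$. We call them \emph{charts} on $\tilde M$.

A chart conjugates a finite index subgroup of $\pi_{\tilde M}$ into $\pi'$. We identify two charts when these homomorphisms agree on a finite index subgroup, and we regard a chart also as such a homomorphism. By Lemma \ref{uniq} the set of charts involves no choices. It has the following properties.

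\begin{itemize}
\item[(C1)] It is nonempty, and $\pi'$ acts on it freely with finitely many orbits. Two charts with the same image differ by a unique element of $\pi_{\tilde M}$.
\item[(C2)] If $M\subset Y$ are blocks of genus at most $27$ and $\tilde M\subset\tilde Y$, then restriction is a bijection from the charts on $\tilde Y$ to the charts on $\tilde M$.
\item[(C3)] If $g\in K$, and $\tilde g$ and $\tilde\varphi$ are lifts of $g$ and $\varphi(g)$, then $\theta\mapsto\tilde\varphi\,\theta\,\tilde g^{-1}$ takes the charts on $\tilde M$ to the charts on $\tilde g\tilde M$. Likewise, the lifts of a mapping class that centralizes $\varphi(K)$ permute the charts on $\tilde M$.
\end{itemize}

Property (C1) follows from Lemma \ref{exist}, and (C3) from the definitions. In (C2), restriction is well defined and onto by Lemmas \ref{nest} and \ref{uniq}. Two charts with the same restriction have the same image. They therefore differ by an element of $\pi_{\tilde Y}$ that centralizes a finite index subgroup of $\pi_{\tilde M}$, and such an element is trivial.

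\section{Extending Coverings of Subsurfaces to a Covering of $R$}

A block of genus $9$ is called \emph{small}. Given disjoint small blocks $M_1,\dots,M_m$, a \emph{tether} is a simple arc in their complement that joins two different ones. A neighborhood of a tether $\beta$ and the two blocks that it joins is a block of genus $18$. This holds for every tether, even when $R$ is nonorientable. By (C2), each lift of $\beta$ gives a bijection between the charts at its two ends. We call it \emph{transport}.

Suppose that three tethers join three small blocks in pairs, and bound a hexagonal disk together with three boundary arcs. The hexagon and the three blocks lie in a block of genus $27$. By (C2) we get:

\begin{itemize}
\item[(C4)] Transport around a lift of such a hexagon is the identity.
\end{itemize}

We will use one fact from surface topology. If $\partial_1$ and $\partial_2$ are the two boundary components of a compact connected surface, then there are disjoint arcs from $\partial_1$ to $\partial_2$ that cut it into a disk. Indeed, take a maximal system of such arcs with connected complement. Every boundary circle of the complement runs along both $\partial_1$ and $\partial_2$. If the complement were not a disk, it would contain a nonseparating arc. We could slide its ends onto $\partial_1$ and $\partial_2$, contradicting maximality.

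Let $A\subset R$ be a connected subsurface containing the $M_j$, and let $\tilde A$ be a lift. Let $\theta$ be a homomorphism from a finite index subgroup of $\pi_{\tilde A}$ to $\pi'$. Suppose that $\theta$ restricts to a chart on every lift of every $M_j$ in $\tilde A$. We say that $\theta$ \emph{respects} a tether in $A$ if, along each lift of the tether in $\tilde A$, these restrictions correspond under transport.

\begin{lemma}\label{agree}
Let $A$ be a block or $A=R$, and let $m\geq2$. Let $\theta,\theta'$ be two homomorphisms as above that respect all tethers in $A$ with an end on $M_1$. If they agree on one lift of $M_1$, then they agree on a finite index subgroup of $\pi_{\tilde A}$.
\end{lemma}

\begin{proof}
Apply the fact above to the complement of the $M_j$ in $A$, with all boundary components other than $\partial M_1$ and $\partial M_2$ capped off. Then join $M_1$ to each remaining $M_j$ inside the resulting disk. We get tethers from $M_1$ whose union with the $M_j$ carries $\pi_1(A)$. The preimage of this union in $\tilde A$ is connected. So $\theta$ and $\theta'$ agree on every lift of $M_1$ in $\tilde A$.

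Let $h$ lie in both domains, and fix a lift $\tilde M_1$. For $u$ in a finite index subgroup of $\pi_{\tilde M_1}$, we have $\theta(u)=\theta'(u)$ and $\theta(huh^{-1})=\theta'(huh^{-1})$. So $\theta'(h)^{-1}\theta(h)$ centralizes a nonabelian subgroup of $\pi'$, and hence is trivial.
\end{proof}

Let $\mathbf M=(M_1,M_2,M_3)$ be three disjoint small blocks. A \emph{development} for $\mathbf M$ is an isomorphism from a finite index subgroup of $\pi$ onto $\pi'$ that restricts to a chart on every lift of every $M_j$ and respects all tethers.

\begin{lemma}\label{develop}
The surface $\Sigma$ is closed. Every chart on a lift $\tilde M_1$ extends to a development for $\mathbf M$. The inverses of all the developments define the same homotopy class of coverings $p_{\mathbf M}:\Sigma\to R$.
\end{lemma}

\begin{proof}
Choose tethers from $M_1$ to $M_2$ that cut the complement of the three blocks into an annulus around $M_3$. Join $M_3$ by a tether to each segment of $\partial M_1$ or $\partial M_2$ on the boundary of this annulus. We call all these tethers \emph{edges}. They cut the complement of the blocks into hexagons, each of which meets all three blocks.

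Collapsing each lift of each $M_j$ to a point turns $\tilde R$ into a simply connected $2$-complex. By (C4), the given chart extends uniquely to a family $\Theta$ of charts on all lifts of the $M_j$ that is invariant under transport along edges. The group $\pi$ acts on the set of such families by precomposition. This action commutes with the action of $\pi'$, which by (C1) is free and has finitely many orbits. So the stabilizer $\pi_0$ of the orbit $\pi'\Theta$ has finite index in $\pi$. There is a homomorphism $\theta:\pi_0\to\pi'$ with $\Theta h=\theta(h)\Theta$. It restricts to the charts of $\Theta$.

\medskip
\noindent Claim 1: $\Sigma$ is closed and $\theta$ is an isomorphism.

\medskip
\noindent Proof: Give $\Sigma$ a complete hyperbolic metric of finite area, and realize the covering components of the $M_j$ with geodesic boundary. They are pairwise disjoint, by Lemma \ref{nest} applied to a block of genus $27$ containing the three $M_j$. We call their lifts to $\tilde\Sigma=\mathbb H^2$ \emph{tiles}. Each chart of $\Theta$ maps a lift of some $M_j$ onto a tile.

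The three charts around a lifted hexagon extend to a chart on a lifted block of genus $27$, and this chart is an embedding. So the three boundary lines adjacent to the hexagon go to three geodesics in the boundary of one component of the complement of the tiles. That component is convex. It therefore contains the right-angled hexagon bounded by these geodesics and their common perpendiculars. We map the lifted hexagon to this right-angled hexagon, with its edges going to the perpendiculars.

Let $\ell$ be a boundary line of a lift of some $M_j$. The chart on that lift carries an orientation of $\ell$ to an orientation of a geodesic $\ell'$. Consider a lifted hexagon with a side on $\ell$. The chart on the lifted block containing it preserves or reverses the cyclic order of the six endpoints of its three lines. So the feet of its two perpendiculars on $\ell'$ occur in the same order as the ends of its two edges on $\ell$. Hence consecutive hexagons along $\ell$ go to consecutive, nonoverlapping hexagons along $\ell'$. They cover $\ell'$, by equivariance under a finite index subgroup of the stabilizer of $\ell$.

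After an adjustment of the charts near their boundary lines, these maps fit together to give a $\theta$-equivariant local homeomorphism $\tilde R\to\mathbb H^2$. The group $\pi_0$ acts cocompactly, so the pulled back metric is complete and the map is a homeomorphism. Thus $\theta$ is injective with cocompact image, and $\Sigma$ is closed.

The images of the hexagons and of the lifts of $M_2$ and $M_3$ miss the interiors of the tiles of $M_1$. So every tile of $M_1$ is the image of a lift of $M_1$. By (C1), every chart on $\tilde M_1$ then belongs to $\Theta h$ for some $h\in\pi$. Hence $\pi$ acts transitively on the families. In particular, for $\gamma\in\pi'$ we have $\gamma\Theta=\Theta h$ for some $h$, and so $\gamma=\theta(h)$.

\medskip
\noindent Claim 2: $\theta$ respects every tether.

\medskip
\noindent Proof: Let $\beta$ join $M_i$ to $M_j$, and let $M_l$ be the third block. Put $\beta$ in minimal position with the edges, allowing its ends to slide. We use induction on the number of crossings. If there are none, then $\beta$ is isotopic to an edge.

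Otherwise, the first edge $e$ that $\beta$ crosses is the side of a hexagon opposite to $M_i$, so $e$ has an end on $M_l$. Cut $\beta$ at the point of $\beta\cap e$ nearest to this end, and join both halves to $M_l$ along $e$. We get a tether from $M_i$ to $M_l$ and a tether from $M_l$ to $M_j$. Each has fewer crossings than $\beta$, and together with $\beta$ they bound a hexagon. The claim follows from (C4).

\medskip
So $\theta$ is a development. Any development gives a family of charts invariant under transport along edges, and is the homomorphism associated with that family. Since $\pi$ acts transitively on the families, the inverses of the developments are conjugate homomorphisms $\pi'\to\pi$. They are injective with finite index image, so they define one homotopy class of coverings.
\end{proof}

\begin{lemma}\label{swap}
If $M_1,M_2,M_3,M_4$ are disjoint small blocks, then $p_{(M_1,M_2,M_3)}=p_{(M_1,M_2,M_4)}$.
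\end{lemma}

\begin{proof}
Let $\theta$ and $\theta'$ be developments for the two triples that extend the same chart on $\tilde M_1$. Let $\beta$ be a tether from $M_1$ to $M_4$ in the complement of the four blocks. There is a block $Y$ of genus $27$ that contains $M_1\cup M_2\cup M_4\cup\beta$ and misses $M_3$.

Let $\tilde Y$ be any lift of $Y$. By (C2), there is a chart on $\tilde Y$ that agrees with $\theta$ on one lift of $M_1$. This chart and $\theta$ both respect all tethers from $M_1$ to $M_2$ in $Y$, including those that pass through $M_4$. By Lemma \ref{agree}, with $A=Y$ and $m=2$, they agree. So $\theta$ restricts to a chart on every lift of $Y$. It follows that $\theta$ restricts to a chart on every lift of $M_4$ and respects $\beta$.

Thus $\theta$ respects all tethers from $M_1$ in the complement of the four blocks. By symmetry, so does $\theta'$. By Lemma \ref{agree}, with $A=R$ and $m=4$, they agree on a finite index subgroup. Centralizers of nonabelian subgroups of $\pi$ are trivial, so their inverses are equal.
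\end{proof}

The definition of a development is symmetric in the three blocks. So by Lemma \ref{swap}, four disjoint small blocks determine a covering, and any three of them determine the same one.

\begin{proof}[Proof of Theorem \ref{C}]
Case 1: $\Sigma$ is orientable. If $R$ is nonorientable of genus $g$, then $Mod_R^*$ is generated by the following classes \cite[Theorem 3.1]{Sz}, \cite{St2}: the twists about a chain of two-sided curves $a_1,\dots,a_{g-1}$, the twist about a curve that meets only $a_4$, and a crosscap slide whose support meets only the two curves at one end of the chain. If $R$ is orientable of genus $g$, then Humphries' generators of the orientation preserving subgroup have the same form, with a chain of length $2g$ and no crosscap slide \cite{FM}. In both cases the chain has length at least $78$.

For $j=1,\dots,4$, let $M_j$ be a regular neighborhood of $a_{20j-19}\cup\dots\cup a_{20j-2}$. These are disjoint small blocks. Let $\mathbf F$ denote this quadruple. The support of each generator $s$ meets at most one of the $M_j$. So for every $g\in Mod_R^*$, the quadruples $g\mathbf F$ and $gs\mathbf F$ share three blocks and determine the same covering.

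By induction on word length, all the quadruples $g\mathbf F$ determine one covering $p$. When $R$ is orientable, we use here that each of them is the image of $\mathbf F$ under an orientation preserving class. For $g\in K$, property (C3) shows that $g\circ p\circ\varphi(g)^{-1}$ is the covering determined by $g\mathbf F$. So it is homotopic to $p$, and $\varphi$ is induced by $p$.

\medskip
Case 2: $\Sigma$ is nonorientable. Let $\hat\Sigma$ be the orientation double cover, with deck involution $\iota$. Taking orientation preserving lifts embeds $Mod_\Sigma^*$ in the centralizer of $\iota$ in $Mod_{\hat\Sigma}^*$ \cite{BC,GGM}. (The exceptions are small surfaces whose groups contain no $\Z^3$.) By Case 1, $\hat\Sigma$ is closed, and the lifted homomorphism is induced by a covering $\hat p:\hat\Sigma\to R$. By (C3), $\hat p\circ\iota$ is homotopic to $\hat p$.

So for each $t\in\pi_1(\Sigma)$ there is a unique $j(t)\in\pi$ such that
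\[
\hat p_*(tut^{-1})=j(t)\,\hat p_*(u)\,j(t)^{-1}\qquad\text{for all } u\in\pi_1(\hat\Sigma).
\]
The map $j$ is an injective homomorphism that extends $\hat p_*$. It is therefore induced by a covering $p:\Sigma\to R$. For $g\in K$, the maps $p\circ\varphi(g)$ and $g\circ p$ induce homomorphisms that agree on $\pi_1(\hat\Sigma)$ after a conjugation. Since centralizers of nonabelian subgroups of $\pi$ are trivial, they then agree on $\pi_1(\Sigma)$. So the two maps are homotopic.
\end{proof}

Theorem \ref{A} follows, since a closed nonorientable surface of genus at least $80$ has Euler characteristic at most $-78$.

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, a finite index subgroup of $Mod_R^*$ embeds in $Mod_\Sigma^*$ only if $\Sigma$ covers $R$. Conversely, suppose that $\Sigma$ covers $R$. The lifts of mapping classes of $R$ form a subgroup of $Mod_\Sigma^*$ that maps with finite kernel onto a finite index subgroup of $Mod_R^*$. Its intersection with a torsion free finite index subgroup of $Mod_\Sigma^*$ gives an embedding.

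A nonorientable covering of degree $d$ has genus $d(g-2)+2$. An orientable covering has even degree $2d$ and genus $d(g-2)+1$. All these surfaces occur. For the first kind, use a surjection $\pi\to\Z_d$ that kills a one-sided curve. For the second kind, use the cyclic coverings of the orientation double cover.

Finally, there are finitely many coverings $\Sigma\to R$ up to homeomorphisms of $\Sigma$, and each mapping class has finitely many lifts to each of them. A finite index subgroup is finitely generated, so it has finitely many embeddings up to conjugation.
\end{proof}

\begin{thebibliography}{GGM}\small

\bibitem[ALS]{ALS} J. Aramayona, C. Leininger, J. Souto, Injections of mapping class groups, Geom. Topol. 13 (2009).
\bibitem[AS]{AS} J. Aramayona, J. Souto, Homomorphisms between mapping class groups, Geom. Topol. 16 (2012).
\bibitem[BM]{BM} J. Behrstock, D. Margalit, Curve complexes and finite index subgroups of mapping class groups, Geom. Dedicata 118 (2006).
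\bibitem[BS]{BS} F. Benirschke, C. Serv\'an, Isometric embeddings of Teichm\"uller spaces are covering constructions, arXiv:2305.04153.
\bibitem[BC]{BC} J. Birman, D. Chillingworth, On the homeotopy group of a non-orientable surface, Proc. Cambridge Philos. Soc. 71 (1972).
\bibitem[DM1]{DM1} G. Daskalopoulos, C. Mese, Infinite energy maps and rigidity, arXiv:2112.13961.
\bibitem[DM2]{DM2} G. Daskalopoulos, C. Mese, Harmonic maps in singular geometry and rigidity, arXiv:2510.13708.
\bibitem[dJO]{dJO} A. J. de Jong, F. Oort, On extending families of curves, J. Algebraic Geom. 6 (1997).
\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem[dP]{dP} R. de Pool, Homomorphisms between pure mapping class groups, arXiv:2410.18796.
\bibitem[dPS]{dPS} R. de Pool, J. Souto, Holomorphic maps between moduli spaces II, arXiv:2412.01257.
\bibitem[FM]{FM} B. Farb, D. Margalit, A Primer on Mapping Class Groups, Princeton University Press, 2012.
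\bibitem[GGM]{GGM} D. L. Gon\c{c}alves, J. Guaschi, M. Maldonado, Embeddings and the (virtual) cohomological dimension of the braid and mapping class groups of surfaces, arXiv:1610.03288.
\bibitem[Ha]{Ha} A. Hatcher, On triangulations of surfaces, Topology Appl. 40 (1991).
\bibitem[Ir1]{Ir1} E. Irmak, Superinjective simplicial maps of complexes of curves and injective homomorphisms of subgroups of mapping class groups, Topology 43 (2004).
\bibitem[Ir2]{Ir2} E. Irmak, Superinjective simplicial maps of complexes of curves and injective homomorphisms of subgroups of mapping class groups II, Topology Appl. 153 (2006).
\bibitem[Ir3]{Ir3} E. Irmak, Complexes of nonseparating curves and mapping class groups, Michigan Math. J. 54 (2006).
\bibitem[IP]{IP} E. Irmak, L. Paris, Injective homomorphisms of mapping class groups of non-orientable surfaces, arXiv:1708.00218.
\bibitem[Iv1]{Iv1} N. V. Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, Internat. Math. Res. Notices (1997), no. 14.
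\bibitem[Iv2]{Iv2} N. V. Ivanov, Subgroups of Teichm\"uller Modular Groups, Amer. Math. Soc., 1992.
\bibitem[KK]{KK} T. Katayama, E. Kuno, The mapping class group of a nonorientable surface is quasi-isometrically embedded in the mapping class group of the orientation double cover, arXiv:2101.11839.
\bibitem[Kra]{Kra} I. Kra, The Carath\'eodory metric on abelian Teichm\"uller disks, J. Analyse Math. 40 (1981).
\bibitem[Mc1]{Mc1} C. McMullen, From dynamics on surfaces to rational points on curves, Bull. Amer. Math. Soc. 37 (2000).
\bibitem[Mc2]{Mc2} C. McMullen, Rigidity of Teichm\"uller curves, Math. Res. Lett. 16 (2009).
\bibitem[Pu]{Pu} A. Putman, A note on the connectivity of certain complexes associated to surfaces, Enseign. Math. 54 (2008).
\bibitem[Ro]{Ro} H. Royden, Automorphisms and isometries of Teichm\"uller space, Ann. of Math. Studies 66 (1971).
\bibitem[Sha]{Sha} K. Shackleton, Combinatorial rigidity in curve complexes and mapping class groups, Pacific J. Math. 230 (2007).
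\bibitem[Shi]{Shi} H. Shiga, On monodromies of holomorphic families of Riemann surfaces and modular transformations, Math. Proc. Cambridge Philos. Soc. 122 (1997).
\bibitem[St1]{St1} M. Stukow, Commensurability of geometric subgroups of mapping class groups, Geom. Dedicata 143 (2009).
\bibitem[St2]{St2} M. Stukow, A finite presentation for the mapping class group of a nonorientable surface with Dehn twists and one crosscap slide as generators, arXiv:1310.2722.
\bibitem[Sz]{Sz} B. Szepietowski, A finite generating set for the level 2 mapping class group of a nonorientable surface, arXiv:1108.3927.

\end{thebibliography}

\end{document}
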